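\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,hyperref}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand\CC{\mathbb{C}}
\newcommand\RR{\mathbb{R}}
\newcommand\ZZ{\mathbb{Z}}
\newcommand\Symm{\mathfrak{S}}
\newcommand\LL{\mathcal{L}}
\newcommand\II{\mathcal{I}}
\newcommand\OT{\Omega\mathcal{T}_g}
\newcommand\GL{\mathrm{GL}_2^+(\RR)}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title{The Hurwitz action and isoperiodic sets in Teichm\"uller space}
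\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, in genus at least four, the abelian differentials with a given cohomology class form a connected subset of the Hodge bundle over Teichm\"uller space, unless they are double covers of a torus. In that case there are infinitely many components. The same holds in genus three, with the possible exception of triple covers. This lifts a theorem of Calsamiglia, Deroin and Francaviglia from homological markings to topological ones. It also shows that homotopic primitive simple branched covers of a torus are isotopic, in the same range of genera and degrees.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Sigma$ be a closed oriented surface of genus $g\geq 2$. Let $\OT$ be the space of nonzero holomorphic $1$-forms on Riemann surfaces marked by $\Sigma$, that is, the Hodge bundle over Teichm\"uller space without its zero section. Taking cohomology classes defines the \emph{period map}
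\[
\Per\colon \OT\longrightarrow H^1(\Sigma;\CC),
\]
whose fibers $\LL(p)=\Per^{-1}(p)$ are the \emph{isoperiodic sets}. If the periods of $p$ form a lattice $\Lambda$, then every surface in $\LL(p)$ is a branched cover of $\CC/\Lambda$, and the degree $\deg(p)$ of this cover depends only on $p$. Otherwise we set $\deg(p)=\infty$. The Torelli group $\II$, consisting of the mapping classes that act trivially on homology, preserves each isoperiodic set. The basic result on the topology of these sets is the following.

\begin{theorem}[Calsamiglia--Deroin--Francaviglia \cite{CDF}]\label{thm:CDF}
If $p$ is in the image of $\Per$ and $\deg(p)\geq 3$, then $\LL(p)/\II$ is connected.
\end{theorem}

The cases $g=2,3$ go back to McMullen \cite{McM}. Together with work of Kapovich \cite{Kap}, the theorem leads to a classification of the leaf closures of the isoperiodic foliation, and to its ergodicity (proved independently by Hamenst\"adt \cite{Ham}). There are analogues for forms with simple poles \cite{CD,ACD}, again with homological markings. See \cite{Win} for other strata and \cite{Far} for a recent survey.

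Theorem~\ref{thm:CDF} does not say whether $\LL(p)$ itself is connected. To our knowledge this question originates with McMullen \cite{McM}, and no isoperiodic set in $\OT$ has previously been shown to be connected. In genus two the answer is negative (Remark~\ref{rem:low genus}).

This paper answers the question completely for $g\geq4$. Our main result, Theorem~\ref{thm:main}, says that $\LL(p)$ is then connected if and only if $\deg(p)\neq2$. We prove the same in genus three, except for the case $\deg(p)=3$, which we leave open. It follows that the fundamental group of a leaf surjects onto the stabilizer of $p$ in the mapping class group (Corollary~\ref{cor:monodromy}), and that homotopy implies isotopy for primitive simple covers of a torus (Theorem~\ref{thm:isotopy}).

The method is adapted from the classification by Lewis and Wang \cite{LW} of Hurwitz orbits in the reflection groups $G(m,p,n)$. They project a factorization to the symmetric group and use Kluitmann's theorem to reach a standard form built from pairs of factors with equal underlying transposition. They then construct Hurwitz paths that return to the standard form and change only the weights, which the projection forgets. We treat covers of a torus in the same way. A pair of equal transpositions is now a tube joining two sheets, and the data forgotten by the projection is the marking. Hurwitz paths that move a single tube turn out to produce all of Johnson's generators of $\II$ \cite{Joh}. Two further tools are a lemma of Nori \cite{Nori} and the use of orbit closures to pass between classes $p$, an idea taken from \cite{Kap,CDF}.

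Section~\ref{sec:background} collects the results that we cite. Section~\ref{sec:main} states and proves the main theorem. Section~\ref{sec:covers} restates it for branched covers, and Section~\ref{sec:open} lists some open problems.

\section{Background}\label{sec:background}

\subsection{Conventions}

From now on $g\geq3$, unless stated otherwise. All homeomorphisms preserve orientation. A \emph{marking} of a surface $X$ is an isotopy class of homeomorphisms $\Sigma\to X$. We write $\Mod(S)$ for the mapping class group of a surface $S$, fixing the boundary, and $T_c$ for the Dehn twist about a curve $c$. A \emph{handle} is a torus with one boundary component. We use \cite{FM} for standard facts on mapping class groups. We usually write $X$ for a pair $(X,\omega)$, and view a class $p$ as a homomorphism from $H=H_1(\Sigma;\ZZ)$ to $\CC$. Throughout, $E=\CC/(\ZZ+i\ZZ)$.

\subsection{Periods}

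The \emph{volume} of $p$ is $\vol(p)=\sum_j \im\big(\overline{p(a_j)}\,p(b_j)\big)$, where $a_j,b_j$ is a symplectic basis of $H$. If $p(H)$ is a lattice, then $\deg(p)$ is $\vol(p)$ divided by its covolume. By Haupt's theorem (see \cite{Kap}), $\LL(p)$ is nonempty exactly when $\vol(p)>0$ and $\deg(p)\geq2$. We consider only such classes.

The map $\Per$ is a holomorphic submersion \cite{CDF}, so each $\LL(p)$ is a complex manifold. A path in an isoperiodic set is called an \emph{isoperiodic path}. The groups $\GL$ and $\Mod(\Sigma)$ act on $\OT$ by commuting homeomorphisms, and $\Per$ is equivariant for both. Hence the number of components of $\LL(p)$ depends only on the orbit of $p$ under $\GL\times\Mod(\Sigma)$.

For $X\in\LL(p)$, let $\Gamma(X)\subseteq\Mod(\Sigma)$ be the stabilizer of the component of $\LL(p)$ that contains $X$. Identifying $\Sigma$ with $X$, this is the group of monodromies of isoperiodic paths that lead from the unmarked surface $X$ back to itself.

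\begin{lemma}\label{lem:criterion}
Suppose that $\deg(p)\geq3$ and $X\in\LL(p)$. Then $\LL(p)$ is connected if and only if $\II\subseteq\Gamma(X)$.
\end{lemma}

\begin{proof}
By Theorem~\ref{thm:CDF}, the group $\II$ permutes the components of $\LL(p)$ transitively.
\end{proof}

The next lemma is a version of Poincar\'e's normal form.

\begin{lemma}\label{lem:poincare}
Any two classes of the same finite degree $d$ lie in one orbit of $\GL\times\Mod(\Sigma)$.
\end{lemma}

\begin{proof}
Arrange that $p(H)=\ZZ+i\ZZ$, and write $p=u+iv$. Choose a symplectic basis such that $v(b_1)=1$ and $v$ vanishes on the other basis vectors. Then $u(a_1)=\vol(p)=d$. Replacing $u$ by $u-u(b_1)v$ makes $u(b_1)=0$. Changing the basis of $\langle a_1,b_1\rangle^\perp$ makes $u$ vanish on $b_2,a_3,\ldots,b_g$. The integer $k=u(a_2)$ is then prime to $d$.

Now replace $(b_1,b_2)$ by $(b_1+a_2,\,b_2+a_1)$. In the new symplectic basis, $u$ takes the coprime values $k,d$ on $a_2,b_2$. Repeating the two normalizations, we reach $p(a_1)=d$, $p(b_1)=i$, $p(a_2)=1$, with all other values zero.
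\end{proof}

If $\deg(p)=\infty$, then after applying an element of $\GL$ the closure of $p(H)$ is $\CC$ or $\RR+i\ZZ$. We need the following part of the classification of orbit closures.

\begin{theorem}[Kapovich \cite{Kap}; see also \cite{CDF}]\label{thm:kapovich}
Let $g\geq3$ and $\vol(p)>0$, and suppose that the closure of $p(H)$ is $\CC$ or $\RR+i\ZZ$. Then the closure of the $\Mod(\Sigma)$-orbit of $p$ contains every class $q$ with $\vol(q)=\vol(p)$ and $\im q(H)=\ZZ$.
\end{theorem}

\subsection{The Hurwitz action}

A branched cover $f\colon X\to E$ is \emph{simple} if each fiber contains at most one critical point, and that point has local degree two. We give $X$ the form $\omega=f^*dz$, whose zeros are the critical points. Moving the branch values is an isoperiodic deformation, because the periods stay in $\ZZ+i\ZZ$.

Let $D\subset E$ be a closed topological disk with no branch value on its boundary, and let $U$ be a component of $f^{-1}(D)$ of degree $k$. Then $U$ is described by a tuple of transpositions that generates $\Symm_k$, and whose product is the monodromy along $\partial D$. Braiding the branch values changes the tuple by \emph{Hurwitz moves}
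\[
(\ldots,t_j,\;t_{j+1},\ldots)\longmapsto(\ldots,t_{j+1},\;t_{j+1}^{-1}t_jt_{j+1},\ldots).
\]

\begin{theorem}[{Kluitmann \cite[Thm.~1]{Klu}}]\label{thm:kluitmann}
Two tuples of transpositions that generate $\Symm_k$ and have the same length and product are related by Hurwitz moves.
\end{theorem}

We use the Hurwitz action through the following two facts. The first is a translation of Theorem~\ref{thm:kluitmann}. The second is the standard description of the lift of a half twist \cite[\S9.4]{FM}.

\begin{lemma}\label{lem:hurwitz}
Let $f\colon X\to E$ be a simple cover.
\begin{enumerate}
\item[(a)] Replace $U$ by another connected simple cover of $D$, with the same number of branch values and the same restriction over $\partial D$. The resulting surface is joined to $X$ by an isoperiodic path that is constant outside $U$.
\item[(b)] Suppose that an embedded arc in $E$ joins two branch values and avoids the others, and that two of its lifts form a closed curve $c$. Then $T_c\in\Gamma(X)$.
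\end{enumerate}
\end{lemma}

\subsection{Johnson's generators}\label{sec:johnson}

A \emph{chain} is a sequence of simple closed curves in which consecutive curves cross once and all other pairs are disjoint. Given a chain $c_1,\ldots,c_{2g+1}$ in $\Sigma$, we may view $\Sigma$ as a double cover of the sphere, branched at points $1,\ldots,2g+2$ placed in order on the equator, so that $c_k$ lies over the equatorial arc from $k$ to $k+1$.

Let $I\subseteq\{1,\ldots,2g+1\}$ have even size at least four. Join the points of $I$ in increasing order by disjoint arcs in the northern hemisphere, and let $N_I\subset\Sigma$ be the preimage of a thin neighborhood of this path. The surface $N_I$ has genus $|I|/2-1$ and two boundary curves $a,a'$. The element $B_I=T_aT_{a'}^{-1}$ of $\II$ is called a \emph{chain map}. Let $\beta,\beta'$ be the boundary curves of $N_{\{1,2,3,4\}}$, which is a regular neighborhood of $c_1\cup c_2\cup c_3$.

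\begin{theorem}[{Johnson \cite[Main Theorem]{Joh}}]\label{thm:johnson}
For $g\geq3$, the group $\II$ is generated by the chain maps together with their conjugates by $T_\beta^{\pm1}$ and $T_{\beta'}^{\pm1}$. In particular, it is finitely generated.
\end{theorem}

Johnson's generating set is a subset of this one. It consists of the odd subchain maps of $(c_1,\ldots,c_{2g})$ and of the chain obtained from $(c_4,\ldots,c_{2g})$ by twisting about $\beta$.

\subsection{Nori's lemma}

\begin{lemma}[{Nori \cite[Lem.~1.5(C)]{Nori}}]\label{lem:nori}
Let $h\colon M\to B$ be a morphism of smooth connected complex varieties. Suppose that the general fiber $M_b$ is connected and that every fiber has a point at which $h$ is a submersion. Then the sequence $\pi_1(M_b)\to\pi_1(M)\to\pi_1(B)\to1$ is exact.
\end{lemma}

\section{The main theorem}\label{sec:main}

\begin{theorem}\label{thm:main}
Let $g\geq3$, and let $p$ be in the image of $\Per$.
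\begin{enumerate}
\item[(a)] If $4\leq\deg(p)\leq\infty$, or if $\deg(p)=3$ and $g\geq4$, then $\LL(p)$ is connected.
\item[(b)] If $\deg(p)=2$, then $\LL(p)$ has infinitely many components.
\end{enumerate}
\end{theorem}

We single out one consequence.

\begin{corollary}\label{cor:monodromy}
Under the hypotheses of Theorem~\ref{thm:main}(a), the orbifold fundamental group of the leaf of the isoperiodic foliation with periods $p$ surjects onto the stabilizer of $p$ in $\Mod(\Sigma)$. In particular, its image contains the Torelli group.
\end{corollary}

The proof has five steps. We first define a standard form for torus covers. Next we construct Hurwitz paths that carry a small handle along an arbitrary path. We use these to move the two ends of a tube, and we show that such motions generate the Torelli group. Finally, we pass from finite to infinite degree.

\subsection{Standard forms}

\begin{definition}
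Let $f\colon X_0\to E$ be a branched cover, and let $w\neq w'$ be points with $f(w)=f(w')$. Take a short vertical segment in $E$ that starts at $f(w)$ and contains no branch value. Slit $X_0$ along its lifts at $w$ and $w'$, and glue the right side of each slit to the left side of the other. We call this \emph{attaching a tube} at $(w,w')$. The two seams form a nonseparating closed curve $F$, the \emph{core} of the tube.
\end{definition}

Attaching a tube raises the genus by one and adds a pair $(t,t)$ of equal transpositions to the monodromy. The core has period zero. By Lemma~\ref{lem:hurwitz}(b), the twist $T_F$ lies in the group $\Gamma$ of the new surface.

\begin{definition}
Let $d\geq3$ and $g\geq2$. Fix a small $\varepsilon>0$, and put $z_k=ik\varepsilon$ and $s_j=[z_{2j-1},z_{2j}]$. The \emph{standard form} $X_{g,d}$ is obtained from the torus
\[
E'=\CC/(d\ZZ+i\ZZ)
\]
by attaching a tube along the slits $s_j$ and $s_j+1$, for each $j=1,\ldots,g-1$.
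\end{definition}

The surface $X_{g,d}$ is a simple cover of $E$ of genus $g$ and degree $d$. We also write $z_1,\ldots,z_{2g-2}$ for its zeros. Label the sheets near the slits by $\ZZ/d\ZZ$. Then every branch value has monodromy $(0\,1)$, and a horizontal loop has monodromy $k\mapsto k+1$. The monodromy group is therefore $\Symm_d$. The periods generate $\ZZ+i\ZZ$, so the period class has degree $d$.

For $1\leq k\leq2g-3$, the lifts of $[z_k,z_{k+1}]$ to the sheets $0$ and $1$ form a closed curve $c_k$. These curves have period zero and form a chain with connected complement. By Lemma~\ref{lem:hurwitz}(b),
\begin{equation}\label{eq:chain}
T_{c_1},\ldots,T_{c_{2g-3}}\in\Gamma(X_{g,d}).
\end{equation}
For $g\geq3$, the surface $X_{g,d}$ is obtained from a copy of $X_{g-1,d}$ by attaching a tube with core $c_1$.

\subsection{Hurwitz paths that move a handle}

In this subsection $f\colon X_0\to E$ is a simple cover of genus $g-1$.

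A \emph{collapse onto $y\in X_0$} is a map $\kappa\colon\Sigma\to X_0$ that sends a handle $S\subset\Sigma$ to $y$ and maps $\Sigma\smallsetminus S$ homeomorphically onto $X_0\smallsetminus\{y\}$. We consider collapses up to isotopy of $\Sigma$. Any two collapses onto $y$ differ by an element of $\Mod(\Sigma)$. If $\alpha$ is a path from $y$ to $y'$, then dragging $y$ along $\alpha$ turns $\kappa$ into a collapse $\alpha_*\kappa$ onto $y'$. This collapse depends only on the homotopy class of $\alpha$ in $X_0$ with fixed endpoints.

Suppose that a component $U$ of the preimage of a disk $D\subset E$ is itself a disk, and that it contains $y$ and at least one zero. To \emph{stabilize $U$} is to replace it by a connected simple cover $U'$ of $D$ with the same boundary and two more branch values. By the Riemann--Hurwitz formula, $U'$ is a handle. Thus $\kappa$ determines a marking of the stabilized surface, up to $\Mod(U')$.

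\begin{lemma}\label{lem:stabilize}
All the marked surfaces obtained in this way from $\kappa$ and $U$ lie in one component of an isoperiodic set. This component does not change if $y$ is dragged within $U$, or if $U$ is replaced by a smaller disk of the same kind.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:hurwitz}(a), we may choose $U'$ as we please. If $U$ is described by the tuple $(t,\ldots)$, choose $U'$ to be described by $(t,t,t,\ldots)$. The arcs joining the first three branch values lift to two closed curves that cross once. The twists about these curves generate $\Mod(U')$, and they lie in $\Gamma$ by Lemma~\ref{lem:hurwitz}(b). This proves the first claim.

Dragging $y$ within $U$ does not alter $\kappa$ over $X_0\smallsetminus U$, and a stabilization of a smaller disk is also a stabilization of $U$. This proves the second claim.
\end{proof}

When $y$ is a zero, we write $\St(\kappa)$ for the component obtained by stabilizing a small disk around $y$.

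\begin{definition}
A path $\alpha$ from a zero $z$ to a zero $z'$ is \emph{free} if $\St(\kappa)=\St(\alpha_*\kappa)$ for a collapse $\kappa$ onto $z$.
\end{definition}

By equivariance under $\Mod(\Sigma)$, the choice of $\kappa$ does not matter. So the set of free paths is closed under homotopy, reversal and concatenation. Freeness is also preserved when $X_0$ is deformed through simple covers and $\alpha$ is carried along, since the stabilizations at both ends deform isoperiodically.

A \emph{connection} is a path $\alpha$ between two distinct zeros that $f$ maps homeomorphically onto an arc containing no other branch value. The arc $f(\alpha)$ has exactly one other lift that starts at the same zero. If this lift also ends at the same zero as $\alpha$, we call it the \emph{twin} of $\alpha$.

\begin{lemma}\label{lem:no twin}
A connection without a twin is free.
\end{lemma}

\begin{proof}
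Let $D$ be a thin neighborhood of $f(\alpha)$. The two transpositions at the ends of $f(\alpha)$ have exactly one letter in common. So the component $U$ of $f^{-1}(D)$ containing $\alpha$ has degree three and two branch values, and is a disk. By Lemma~\ref{lem:stabilize}, both $\St(\kappa)$ and $\St(\alpha_*\kappa)$ are obtained by stabilizing $U$.
\end{proof}

\begin{example}
In Lemma~\ref{lem:no twin}, stabilizing at the two ends of $\alpha$ gives the tuples
\[
\big((12),(12),(12),(23)\big)\quad\text{and}\quad\big((12),(23),(23),(23)\big).
\]
A Hurwitz path between them carries the handle from one zero to the other. The argument does not apply to a connection with a twin, because then $U$ is an annulus.
\end{example}

\begin{proposition}\label{prop:free}
Let $g\geq3$ and $d\geq3$, with $(g,d)\neq(3,3)$. Then every path between zeros of $X_0=X_{g-1,d}$ is free.
\end{proposition}

\begin{proof}
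Put $m=g-2$, so that the zeros are $z_1,\ldots,z_{2m}$. We use the coordinate $x+iy$ of $E'$.

\emph{Step 1: one of the two seams over $s_1$ is free.}

Suppose first that $d\geq4$. The part of $X_0$ between the heights of $z_1$ and $z_2$ consists of two horizontal cylinders, of circumferences $1$ and $d-1$. Each has $z_1$ exactly once on its bottom and $z_2$ exactly once on its top, directly above $z_1$. For $j\in\ZZ$, let $\alpha_j$ be the straight segment from $z_1$ to $z_2$ in the narrow cylinder with vector $j+i\varepsilon$. It is a connection, and $\alpha_0$ is a seam. The other lift of $f(\alpha_j)$ from $z_1$ crosses the wide cylinder, so $\alpha_j$ has a twin exactly when $d-1$ divides $j$. Hence $\alpha_1$ and $\alpha_2$ are free. Since $\alpha_0$ is homotopic to $\alpha_1\alpha_2^{-1}\alpha_1$, it is free too.

Suppose instead that $g\geq4$, so that there is a second tube. Translate $s_2$ horizontally by $1+\eta$, where $\eta>0$ is small, and then lower it to the height of $s_1$. This is a deformation through simple covers that leaves the first tube in place. The slits of the second tube now lie at $x=1+\eta$ and $x=2+\eta$, and its monodromy is $(1\,2)$.

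In the strip $1\leq x\leq1+\eta$, join $z_1$ to $z_3$ and $z_3$ to $z_2$ by straight segments. Since $d\geq3$, the transpositions $(0\,1)$ and $(1\,2)$ differ, so these connections have no twins. They bound a triangle whose third side is a seam over $s_1$. That seam is therefore free.

\emph{Step 2: for each $k$, both arcs of $c_k$ from $z_k$ to $z_{k+1}$ are free.}

All the branch values have monodromy $(0\,1)$. So any braid of them in a disk around $[z_1,z_{2m}]$ gives a deformation through simple covers from $X_0$ back to itself, and its monodromy preserves the set of free paths. The half twist along $s_1$ exchanges the two seams over $s_1$, so both are free. A suitable braid carries $s_1$ to $[z_k,z_{k+1}]$, which proves the claim.

\emph{Step 3: three more free paths.}

Cutting $X_0$ along the curves $c_k$ gives the torus $E'$ slit along $[z_1,z_{2m}]$ and $[z_1,z_{2m}]+1$. Consider the following three straight segments from the first slit to the second:
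\[
[\,z_1,\;z_2+1\,],\qquad[\,z_{2m},\;z_1+1+i\,],\qquad[\,z_{2m},\;z_1+1-d+i\,].
\]
Each is a connection, because the height along it is strictly increasing, varies by less than $1$, and does not pass the height of another zero. In each case the other lift with the same starting zero ends at $x\equiv2\pmod d$, where there is no slit. So all three are free by Lemma~\ref{lem:no twin}.

The three segments have disjoint interiors. After collapsing each slit to a point, they form a theta graph whose cycles generate $d\ZZ+i\ZZ$, so its complement is a disk. Together with the arcs of Step~2, they thus form a graph in $X_0$ whose vertices are the zeros, whose edges are free, and whose complement is a disk. Every path between zeros is homotopic to an edge path in this graph.
\end{proof}

\subsection{Hurwitz paths that move a tube}

\begin{definition}
Let $X\in\LL(p)$, and let $F\subset X$ be a nonseparating curve. Let $K_F$ be the group of mapping classes that preserve $p$, fix $F$ pointwise, and become trivial when $X$ is cut along $F$ and the two new boundary circles are capped with disks.
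\end{definition}

\begin{proposition}\label{prop:tube}
Let $g\geq3$ and $d\geq3$, with $(g,d)\neq(3,3)$. Let $X$ be obtained from $X_0=X_{g-1,d}$ by attaching a tube with core $F$. Then $K_F\subseteq\Gamma(X)$.
\end{proposition}

\begin{proof}
Let $\Delta\subset X_0\times X_0$ be the diagonal, let $M=(X_0\times X_0)\smallsetminus\Delta$, and define
\[
h\colon M\to E,\qquad h(w,w')=f(w)-f(w').
\]
Let $C=h^{-1}(0)$, and let $C^\circ\subset C$ be the set of pairs for which $f(w)$ is not a branch value. The tube of $X$ is attached at a point of $C^\circ$, which we take as base point.

\emph{Step 1: a description of $K_F$.}

Topologically, a tube can be attached at any point of $M$. A path in $M$ carries a marking of the surface at its start to a marking of the surface at its end, well defined up to twists about the core. Over points of $C^\circ$ these twists lie in $\Gamma$, so they may be ignored.

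Since $X_0$ has genus at least two, the Birman exact sequence shows that each $\varphi\in K_F$ is, up to a power of $T_F$, the monodromy of a loop $\gamma$ in $M$. Along $\gamma$, the period of a cycle that crosses $F$ once changes by $\pm h_*(\gamma)\in\pi_1(E)=\ZZ+i\ZZ$. As $\varphi$ preserves $p$, we have $h_*(\gamma)=0$.

\emph{Step 2: a normal form for $\gamma$.}

On $X_0\times X_0$, the function $f(w)-f(w')$ has a critical point only where $w$ and $w'$ are both zeros. The branch values are distinct, so the critical points over $0$ are the points $(z_k,z_k)$. Near such a point the function is $s^2-s'^2$ in suitable coordinates. Thus its fiber over $0$ is the union of two smooth curves $\overline C$ and $\Delta$, which cross transversally at these points. The curve $C$ is connected because the monodromy group $\Symm_d$ of $f$ is $2$-transitive.

For small $e\neq0$, the fiber $C_e=h^{-1}(e)$ is obtained from $\overline C\cup\Delta$ by smoothing the nodes. In particular it is connected. Every fiber of $h$ is a nonempty curve and $h$ has finitely many critical points, so Lemma~\ref{lem:nori} applies. It shows that $\gamma$ is homotopic to a loop in $C_e$, after moving the base point along a short path.

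Fix a thin tubular neighborhood $V$ of $\Delta$, which meets $\overline C$ in small disks around the nodes. If $e$ is small enough, then $C_e$ is the union of two pieces glued along circles near the nodes. One piece lies in $V\smallsetminus\Delta$. The other is isotopic in $M$ to the complement in $\overline C$ of smaller disks around the nodes, by an isotopy that keeps the gluing circles in $V$. Moreover, paths in the smooth curve $C$ can be pushed off the finite set $C\smallsetminus C^\circ$.

So $\gamma$ is homotopic in $M$ to a concatenation of paths that lie alternately in $C^\circ$ and in $V\smallsetminus\Delta$, whose break points lie in $C^\circ$ close to the nodes.

\emph{Step 3: following $\gamma$.}

At each break point we have a marked cover of $E$. A path in $C^\circ$ is an isoperiodic path of such covers, so it does not change the component.

Consider a path in $V\smallsetminus\Delta$ from a break point near $(z_j,z_j)$ to a break point near $(z_k,z_k)$. Along it, the two ends of the tube stay in a small moving disk. This disk and the tube form a handle, and collapsing the handle turns the marking into a collapse onto a point of $X_0$. So the path takes a collapse $\kappa$ onto $z_j$ to the collapse $\alpha_*\kappa$, for some path $\alpha$ from $z_j$ to $z_k$.

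At the first break point, the tube joins the two sheets of a small disk around $z_j$. Attaching it is therefore a stabilization of this disk, and the marked cover lies in $\St(\kappa)$. For the same reason, the marked cover at the second break point lies in $\St(\alpha_*\kappa)$. These components are equal by Proposition~\ref{prop:free}.

Hence the marked covers at the two ends of $\gamma$ lie in the same component, and $\varphi\in\Gamma(X)$.
\end{proof}

\subsection{Generating the Torelli group}

\begin{proposition}\label{prop:torelli}
If $g\geq3$, $d\geq3$ and $(g,d)\neq(3,3)$, then $\II\subseteq\Gamma(X_{g,d})$.
\end{proposition}

\begin{proof}
Write $\Gamma=\Gamma(X_{g,d})$, and identify $\Sigma$ with $X_{g,d}$. The chain $c_1,\ldots,c_{2g-3}$ has connected complement, so it extends to a chain $c_1,\ldots,c_{2g+1}$. We use the notation of Section~\ref{sec:johnson}, and we call the branch points $1,\ldots,2g-2$ of the sphere \emph{ordinary}. By Theorem~\ref{thm:johnson}, it suffices to show that $\Gamma$ contains $T_\beta$, $T_{\beta'}$ and all the chain maps.

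By Proposition~\ref{prop:tube}, $K_{c_1}\subseteq\Gamma$. Let $F$ be the closed curve over an arc that joins two ordinary points within one hemisphere. This arc can be isotoped into a neighborhood of the equatorial arc from $1$ to $2g-2$. Hence $F=\psi(c_1)$ for some product $\psi$ of the twists in \eqref{eq:chain} and their inverses. Since $\psi\in\Gamma$, it preserves $p$, and so
\begin{equation}\label{eq:KF}
K_F=\psi K_{c_1}\psi^{-1}\subseteq\Gamma.
\end{equation}

\emph{The twists $T_\beta$ and $T_{\beta'}$.} Since $g\geq3$, the curve $c_3$ is among those in \eqref{eq:chain}. The curves $\beta$, $c_1$, $c_3$ bound a pair of pants. So $\beta$ has period zero, and it becomes isotopic to $c_3$ after cutting along $c_1$ and capping. Thus $T_\beta T_{c_3}^{-1}\in K_{c_1}$, and $T_\beta\in\Gamma$. The same argument applies to $\beta'$.

\emph{The chain maps.} Let $B_I=T_aT_{a'}^{-1}$. We choose one side $N$ of $a\cup a'$, as follows.
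\begin{itemize}
\item If $I$ does not contain all three of $2g-1,\,2g,\,2g+1$, let $N=N_I$, and use the northern hemisphere.
\item Otherwise, let $N$ be the closure of $\Sigma\smallsetminus N_I$, and use the southern hemisphere.
\end{itemize}
In either case $N$ is a double cover of a disk with $2k+2$ branch points, where $k$ is the genus of $N$, and at least $2k$ of these points are ordinary. Join $2k$ ordinary points in pairs by disjoint arcs that lie in this disk and in the chosen hemisphere. Let $F_1,\ldots,F_k$ be the closed curves over these arcs.

Two branch points remain unused, so $N$ stays connected when it is cut along all the $F_j$, and the result has genus zero. We can therefore find disjoint curves
\[
a=a_0,\ a_1,\ \ldots,\ a_k=a'
\]
such that $a_{j-1}$ and $a_j$ bound a two-holed torus in which $F_j$ is nonseparating. (If $k=0$, then $a$ and $a'$ are isotopic and $B_I$ is trivial.)

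The map $T_{a_{j-1}}T_{a_j}^{-1}$ lies in $\II$, so it preserves $p$. It fixes $F_j$. After cutting along $F_j$ and capping, the curves $a_{j-1}$ and $a_j$ bound an annulus, so the map becomes trivial. It thus lies in $K_{F_j}$, and in $\Gamma$ by \eqref{eq:KF}. The product of these $k$ maps is $B_I$.
\end{proof}

\subsection{Proofs of the main theorem and its corollary}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
(a) Suppose first that $d=\deg(p)$ is finite. By Lemma~\ref{lem:poincare}, we may assume that $p$ is the period class of $X_{g,d}$. Then $\LL(p)$ is connected by Proposition~\ref{prop:torelli} and Lemma~\ref{lem:criterion}.

Now suppose that $\deg(p)=\infty$. We may assume that the closure of $p(H)$ is $\CC$ or $\RR+i\ZZ$. Let $q$ be the period class of $X_{g,4}$, stretched horizontally so that $\vol(q)=\vol(p)$. We have just shown that $\LL(q)$ is connected. Fix $X\in\LL(q)$ and a finite generating set $\varphi_1,\ldots,\varphi_r$ of $\II$, and join $X$ to each $\varphi_jX$ by a path in $\LL(q)$.

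Since $\Per$ is a submersion, these paths are covered by finitely many charts in which $\Per$ is the projection from a product of balls. It follows that any $X'$ close enough to $X$ is joined to each $\varphi_jX'$ by an isoperiodic path. Hence $\II\subseteq\Gamma(X')$ for all $X'$ in a neighborhood of $X$.

The image of this neighborhood under $\Per$ is a neighborhood of $q$. By Theorem~\ref{thm:kapovich}, it contains a class $p'$ in the $\Mod(\Sigma)$-orbit of $p$. By Lemma~\ref{lem:criterion}, $\LL(p')$ is connected, and therefore so is $\LL(p)$.

(b) Each $X\in\LL(p)$ is a double cover of a torus. The mapping class $\sigma_X$ of its deck involution is a locally constant function on $\LL(p)$, and $\sigma_{\varphi X}=\varphi\sigma_X\varphi^{-1}$ for $\varphi\in\II$.

Fix $X$. The action of $\sigma_X$ on $H$ has both eigenvalues $1$ and $-1$. Every primitive vector of $H$ spans the intersection of two unimodular symplectic planes, so $\sigma_X$ cannot preserve all such planes. Hence some curve $\delta$ bounding a handle satisfies $\sigma_X(\delta)\neq\delta$. No nonzero power of $T_\delta$ commutes with $\sigma_X$, so the involutions $T_\delta^k\sigma_XT_\delta^{-k}$ are pairwise distinct. The points $T_\delta^kX$ therefore lie in distinct components of $\LL(p)$.
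\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:monodromy}]
The image of the fundamental group of the leaf through $X$ is $\Gamma(X)$. When $\LL(p)$ is connected, this is the whole stabilizer of $p$.
\end{proof}

\begin{remark}\label{rem:low genus}
In genus two, $\LL(p)/\II$ is a disk punctured at a discrete set \cite{McM}. The punctures correspond to splittings of $H$ into two symplectic planes on which $p$ has positive volume, and the loops around them give separating twists. The abelianization of $\II$ is free on the set of \emph{all} splittings \cite{Mess}. Some splitting always fails the positivity condition, so $\LL(p)$ is disconnected.

In genus three, $\LL(p)/\II$ also maps onto an open subset of a contractible Siegel space. However, this map is a double cover, branched along the hyperelliptic locus. So the fundamental group need not be generated by loops around nodal curves, and the argument above does not apply.
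\end{remark}

\section{A reformulation in terms of branched covers}\label{sec:covers}

A branched cover is \emph{primitive} if it is surjective on fundamental groups. Gabai and Kazez \cite{GK} proved that two primitive simple covers $\Sigma\to E$ of the same degree differ by homeomorphisms of the source and target. When the covers are homotopic, one may ask for the homeomorphisms to be isotopic to the identity. For simple triple covers of the sphere, the analogous statement is that every mapping class is the lift of a braid, which is due to Hilden \cite{Hil} and Berstein--Edmonds \cite{BE}.

\begin{theorem}\label{thm:isotopy}
Let $g\geq3$ and $d\geq3$, with $(g,d)\neq(3,3)$. Two primitive simple covers $f_0,f_1\colon\Sigma\to E$ of degree $d$ are homotopic if and only if they are joined by a path of simple covers.
\end{theorem}

\begin{proof}
Only one implication needs proof. If $f_0$ and $f_1$ are homotopic, then pulling back the complex structure and the form $dz$ gives two points of a single isoperiodic set $\LL(p)$, with $\deg(p)=d$. This is a connected complex manifold by Theorem~\ref{thm:main}. The covers that are not simple form a proper analytic subset of it, so the two points are joined by a path $(X_t,\omega_t)$ of simple covers.

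Represent the markings by a continuous family of homeomorphisms $\Sigma\to X_t$, and integrate $\omega_t$. This gives a path of simple covers $\Sigma\to E$ that starts at $f_0$. It ends at a cover that differs from $f_1$ by a translation of $E$ and a homeomorphism of $\Sigma$ isotopic to the identity. Both can be undone through simple covers.
\end{proof}

\section{Open problems}\label{sec:open}

\subsection{Triple covers of genus three?}

The case $(g,d)=(3,3)$ is the only one that Theorem~\ref{thm:main} leaves undecided for $g\geq3$. The hypothesis $(g,d)\neq(3,3)$ enters only in Step~1 of Proposition~\ref{prop:free}: in this case $\alpha_2$ has a twin, and there is no second tube to use instead. Are the seams of $X_{2,3}$ free? If so, then our proof applies unchanged.

\subsection{Bases of higher genus?}

Does Theorem~\ref{thm:isotopy} hold for covers of a surface of genus at least two? The notions of stabilization and free path make sense over any base. However, the proof of Proposition~\ref{prop:tube} uses the group law on $E$ to define the map $h$.

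\subsection{Higher homotopy groups?}

The Hodge bundle over Teichm\"uller space is contractible. Is $\LL(p)$ simply connected when $g$ is large and $\deg(p)=\infty$? Does its connectivity grow with $g$?

\end{document}
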